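\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\D{\mathbb D}
\def\T{\mathcal T}
\def\Q{\mathcal Q}
\def\SS{\mathcal S}
\def\OO{\mathcal O}
\def\e{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\def\Ric{\operatorname{Ric}}
\def\tr{\operatorname{tr}}
\def\grad{\operatorname{grad}}

\begin{document}

\title{Einstein Metrics on $T^2\times S^3$ and Related Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $T^2\times S^3$ admits Einstein metrics. More generally, the product of $S^3$ with any closed orientable surface carries infinitely many Einstein metrics of negative scalar curvature, with unbounded volume. In particular $S^2\times S^3$ has Einstein metrics of both signs.
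\end{abstract}

\maketitle

\section{Introduction}

It is a basic open question whether every closed manifold of dimension at least five carries an Einstein metric \cite{Bes87}. In dimension four the answer is no: products such as $T^2\times S^2$ and $S^1\times S^3$ are excluded by their Euler characteristic. In dimension five the richest source of examples has been Sasakian geometry \cite{BG08}, but Sasaki--Einstein manifolds have finite fundamental group. Boyer and T{\o}nnesen-Friedman \cite{BTF13} discovered that $T^2\times S^3$ is Sasakian and has many extremal Sasaki metrics, some of constant scalar curvature. None of these can be Einstein. In this paper we show that $T^2\times S^3$ nevertheless admits Einstein metrics, as does the product of $S^3$ with every closed orientable surface.

An Einstein metric on $T^2\times S^3$ cannot be found by a symmetry ansatz. By the theorems of Myers and Cheeger--Gromoll its scalar curvature is negative, so by Bochner's theorem it has no Killing fields. The standard sources of closed negative Einstein manifolds are K\"ahler geometry, locally symmetric spaces, the Dehn fillings of Anderson and Bamler \cite{And06,Bam12}, and the branched covers introduced by Fine and Premoselli \cite{FP20}. In dimension five these yield only aspherical manifolds. To our knowledge no Einstein metric was known on the product of $S^3$ with a surface of positive genus, and no negative one on $S^2\times S^3$. For Einstein metrics of both signs on one manifold in higher dimensions see \cite{CL97,LL26}.

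Several ideas used below come from elsewhere. Riemannian black hole metrics serve as gluing models in \cite{And06,Bam12} and, in the Ricci flat case, in \cite{Kerr26}. Reductions of curvature equations to the Teichm\"uller space of a fibre appear in \cite{Mon89,Fin04}. Solving modulo a finite dimensional space and then balancing follows Kapouleas \cite{Kap90}. The new ingredient is the mechanism by which the obstructions are balanced.

The paper is organized as follows. Section 2 collects facts on the Einstein operator and on Weil--Petersson geometry. In Section 3 we construct our 5-manifolds and determine their diffeomorphism type. Section 4 controls the geometry of the hyperbolic 3-manifolds that enter the construction. Section 5 treats the Ricci flat model, and Section 6 the Weil--Petersson geodesic that governs the gluing. Approximate solutions are built in Section 7 and corrected in Section 8.

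Here is the idea. Start from a twisted product of a very long hyperbolic homology sphere $N$ and a hyperbolic surface $F$. It is Einstein, and it has the homology of $S^3\times F$. We remove two handles of $F$, and with them all of $\pi_1(N)$, by surgery on four closed geodesics of $F$. Geometrically, each surgery inserts a small Ricci flat metric on $\R^2\times S^3$, and this requires the geodesic to be short. There are two difficulties. Curves that cross cannot be short simultaneously. Moreover, the surgery is obstructed: it exerts a force that shrinks the geodesic further. These difficulties cancel each other. We let the metric of $F$ vary along $N$, so that two of the curves are short at one end of $N$ and the other two at the other end. To leading order the Einstein equation says that $F$ follows a Weil--Petersson geodesic, and the tension of this geodesic balances the four forces.

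\begin{theorem}\label{main}
Let $\Sigma_q$ be the closed orientable surface of genus $q\geq 0$. Then $\Sigma_q\times S^3$, with its standard smooth structure, carries a sequence of Riemannian metrics $g_L$ with
$$\Ric(g_L)=-g_L,\qquad \operatorname{Vol}(g_L)\to\infty .$$
In particular:
\begin{itemize}
\item $T^2\times S^3$ admits infinitely many pairwise non-homothetic Einstein metrics.
\item $S^2\times S^3$ admits Einstein metrics of both positive and negative scalar curvature.
\end{itemize}
\end{theorem}

\begin{remarks}
1. The Einstein constant at unit volume is locally constant on the moduli space of Einstein metrics \cite[Chapter 12]{Bes87}. So for every $q$ this moduli space has infinitely many components.

2. The manifold $T^2\times S^3$ underlies the compact Lie group $T^2\times SU(2)$. It has infinite abelian fundamental group, admits positive scalar curvature, and collapses with bounded curvature. Thus these properties together do not obstruct negative Einstein metrics in dimension five.

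3. The homology class of $F$ survives the surgeries, so the method does not reach $S^5$ or $S^1\times S^4$.
\end{remarks}

\section{Preliminaries}

\subsection{The Einstein Operator}
On symmetric 2-tensors let $\delta=-\operatorname{div}$, with adjoint $\delta^*$, and let $\mathcal B=\delta+\frac12d\tr$. With $\Delta_{\rm Lic}$ the Lichnerowicz Laplacian, put
$$P=\tfrac12\Delta_{\rm Lic}+1 .$$
This is the linearization at $w=0$ of
\begin{equation}\label{Phi}
\Phi(w)=\Ric(g_0+w)+(g_0+w)+\delta^*_{g_0+w}\mathcal B_{g_0}w .
\end{equation}
If $\Ric=-g$ then $2P=\nabla^*\nabla-2\mathring R$. On 1-forms, $2\mathcal B\delta^*=\nabla^*\nabla-\Ric$.

For a hyperbolic metric $h$ on a closed surface $F$, let $\Q(h)$ be the space of trace-free, divergence-free symmetric 2-tensors. Let $\delta_0^*$ be the trace-free part of $\delta^*$. The following form of Koiso's estimates \cite{Koi78} is uniform in the metric.

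\begin{lemma}\label{koiso}
On a closed 3-manifold of curvature $-\frac12$ we have $2P\geq\frac12$. On a closed surface of curvature $-1$, the kernel of $P$ is $\Q(h)$, and $2P\geq2$ on its orthogonal complement. On 1-forms of such a surface, $\nabla^*\nabla\geq1$ and $\delta\delta_0^*\geq1$.
\end{lemma}

\begin{proof}
On multiples of the metric, $-2\mathring R=2$. For trace-free $w$ in dimension $n$ and curvature $K$ we have $\mathring Rw=-Kw$ and
$$\|\nabla w\|^2=\tfrac12\|d^\nabla w\|^2+\|\delta w\|^2-nK\|w\|^2 .$$
This proves the first claim. On the surface it gives $\<2Pw,w\>=2\|\delta w\|^2$. Bochner's formula gives $\nabla^*\nabla\geq1$ on 1-forms, so $\delta\delta_0^*=\frac12(\nabla^*\nabla+1)\geq1$. A trace-free $w\perp\Q(h)$ lies in the image of $\delta_0^*$, whence $\|\delta w\|\geq\|w\|$.
\end{proof}

\subsection{Weil--Petersson Geometry}
Let $\T$ be the Teichm\"uller space of $F$. We identify its tangent space at $h$ with $\Q(h)$ and use the $L^2$ norm as the Weil--Petersson metric. Its complex structure is $J$. A curve in $\T$ has a {\it horizontal lift}, that is, a curve of hyperbolic metrics with $\dot h\in\Q(h)$. Along it the area form is constant, and a field $Z(t)\in\Q(h(t))$ is parallel exactly when $\dot Z\perp\Q(h)$; see \cite{Tro92}.

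For a simple closed curve $\alpha$ let $\ell_\alpha$ be its geodesic length. Let $x_\alpha$ be the constant multiple of $\ell_\alpha^{1/2}$ whose gradient $\lambda_\alpha$ has length tending to $1$ as $\ell_\alpha\to0$. We use the following results, for which see Wolpert \cite{Wol03,Wol08}.
\begin{enumerate}
\item[(W1)] $\T$ is geodesically convex and negatively curved. Its completion $\overline\T$, the space of marked noded surfaces, is CAT(0). An open geodesic segment lies in $\T$ unless some curve is pinched at both endpoints.
\item[(W2)] $x_\alpha$ is convex and $\operatorname{Hess}\ell_\alpha>0$. For a multicurve $A$, the set $\SS_A\subset\overline\T$ where all curves of $A$ are pinched is closed and convex, and $d(\cdot,\SS_A)^2\leq\sum_{\alpha\in A}x_\alpha^2$.
\item[(W3)] If $\alpha,\alpha'$ are disjoint or equal and of length at most $1$, then
\begin{gather*}
\<\lambda_\alpha,\lambda_{\alpha'}\>=\delta_{\alpha\alpha'}+O(x_\alpha^3x_{\alpha'}^3),\qquad \<\lambda_\alpha,J\lambda_{\alpha'}\>=0,\\
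\nabla_U\lambda_\alpha=3x_\alpha^{-1}\<J\lambda_\alpha,U\>J\lambda_\alpha+O(x_\alpha^3|U|).
\end{gather*}
\end{enumerate}
Along a curve $c$ of bounded speed put $n_\alpha=(\<\lambda_\alpha,\dot c\>^2+\<J\lambda_\alpha,\dot c\>^2)^{1/2}$. The singular terms from (W3) cancel in the derivative of $n_\alpha^2$. Hence, while $\ell_\alpha\leq1$,
\begin{equation}\label{nder}
|\dot x_\alpha|\leq n_\alpha,\qquad |\dot n_\alpha|\leq C\bigl(x_\alpha^3+|\nabla_t\dot c|\bigr).
\end{equation}

\section{The Diffeomorphism Types}\label{top}

Fix the genus $q$ and an integer $m$, which will be chosen large in Section \ref{model}. Let $\D_m=\<\varrho,\varsigma\>\subset SO(3)$ be the dihedral group, where $\varrho$ is a rotation through $2\pi/m$ and $\varsigma$ is a half-turn.

\subsection{The 3-Manifolds}
We need the following case of Kawauchi's theorem on almost identical imitations with the hyperbolic covering property \cite[Theorem 1.1]{Kaw92}; see also \cite{Kaw89}.

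\begin{theorem}[Kawauchi]\label{kaw}
Let $\mathcal L$ be a proper 1-manifold in $Y=S^2\times[0,1]$ that meets each boundary sphere in at least three points. There is a smooth involution of $Y\times[-1,1]$, equal to $(x,t)\mapsto(x,-t)$ on the boundary and near $\mathcal L\times[-1,1]$, whose fixed set is a 3-manifold $Y^*\supset\mathcal L^*=\mathcal L\times\{0\}$ with the following properties.
\begin{enumerate}
\item After any one component of $\mathcal L$ is deleted, the pairs $(Y^*,\mathcal L^*)$ and $(Y,\mathcal L)$ become diffeomorphic relative to the boundary.
\item Every finite regular cover of $Y^*$ branched along $\mathcal L^*$ is, after its boundary spheres are capped off, hyperbolic with totally geodesic non-torus boundary.
\end{enumerate}
\end{theorem}

Let $\D_m$ act on $S^3$ by suspension. The quotient is $S^3$, branched over a theta graph whose edges have orders $m,2,2$. Write the quotient as a union of two balls about the vertices and $L+1$ consecutive copies $Y_0,\dots,Y_L$ of $Y$. Isotope the edge of order $m$ into a zigzag that turns once in $Y_L$ and once in $Y_0$. The graph then meets each of $Y_1,\dots,Y_{L-1}$ in five vertical arcs. Replace each $Y_i$ by $Y_i^*$, using the same imitation for all $0<i<L$. Let $N=N_L$ be the corresponding branched $\D_m$-cover. It has two $\D_m$-fixed points $p_1,p_2$, and
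$$N=X_0\cup\dots\cup X_L .$$
The blocks $X_i$ cover the $Y_i^*$, with the balls added to the two end blocks. They are of three types, independent of $L$. By Theorem \ref{kaw}(2) they are compact hyperbolic manifolds with totally geodesic boundary. So $N$ is hyperbolic by Thurston's theorem, and by the orbifold theorem \cite{BLP05} we may assume that $\D_m$ acts by isometries. We normalize the curvature of $g_N$ to be $-\frac12$.

\begin{lemma}\label{Ntop}
$N$ bounds a contractible 4-manifold $W$ over which the action of $\D_m$ extends. The quotient of $\pi_1(N,p_1)$ by the relations $\varrho(x)=x$ is trivial.
\end{lemma}

\begin{proof}
The involutions of Theorem \ref{kaw} fit together and extend over the two balls. The resulting involution is the standard reflection on the boundary, so it acts trivially on the fundamental group of the complement of the branch set. It therefore lifts to an equivariant reflection of $S^3\times[-1,1]$ with fixed set $N$. Each half is a retract of $S^3\times[-1,1]$ and contains a boundary sphere. So each half is simply connected and has the homology of that sphere. Attaching a 4-ball to one half gives $W$.

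The quotient $N/\<\varrho\>$ is the double cover branched along the two edges of order $2$. By Theorem \ref{kaw}(1) these form an unknot in $S^3$, so $N/\<\varrho\>=S^3$. The singular set of the action of $\<\varrho\>$ is a single circle through $p_1$. By \cite{Arm68}, the group in the statement is therefore $\pi_1(N/\<\varrho\>)=1$.
\end{proof}

\subsection{The Curves}
From now on $F$ has genus $q+2$, and $\iota$ is a hyperelliptic involution of $F$.

\begin{lemma}\label{curves}
There are multicurves $A=\{\alpha_1,\alpha_2\}$ and $B=\{\beta_1,\beta_2\}$, consisting of $\iota$-invariant curves, such that
\begin{enumerate}
\item every essential simple closed curve crosses a curve of $A\cup B$;
\item the complex $K$ obtained by attaching discs to $F$ along the four curves is homotopy equivalent to $\Sigma_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Begin with the standard $\iota$-invariant curves $\alpha_i^0,\beta_i$ of two handles. They satisfy (2). The boundary $d_i$ of the $i$th handle is $\iota$-invariant and lies in the normal closure of $\alpha_i^0$. Apply to $d_i$ a high power of an $\iota$-equivariant pseudo-Anosov map of $F\setminus\alpha_i^0$. This gives a second such curve $d_i'$, and $\alpha_i^0$ is the only curve disjoint from both $d_i$ and $d_i'$.

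The Dehn twists about $d_1,d_1',d_2,d_2'$ thus generate an infinite irreducible group. By \cite{Iva92} it contains a pseudo-Anosov map $f$. This map commutes with $\iota$. It preserves the normal closure of $\{\alpha_1^0,\alpha_2^0\}$ and acts trivially on the quotient of $\pi_1(F)$ by it. Put $\alpha_i=f^k(\alpha_i^0)$. For large $k$ we get (1).

The map $f^{-k}$ identifies $K$ with the complex built from the curves $\alpha_i^0$ and $f^{-k}(\beta_i)$. Once the discs along the $\alpha_i^0$ are attached, $f^{-k}(\beta_i)$ is homotopic to $\beta_i$. This gives (2).
\end{proof}

By (2), the four curves form a basis of a direct summand of $H_1(F;\Z)$, and $H_2(F;\Z)\to H_2(K;\Z)$ is an isomorphism.

\subsection{The 5-Manifolds}
Choose a homomorphism $H_1(F;\Z)\to\<\varrho\>$ sending each of the four oriented curves to $\varrho$. Let $M'\to F$ be the flat $N$-bundle with this holonomy. Since $\iota_*=-1$ on $H_1(F;\Z)$, the maps $\varrho\times1$ and $\varsigma\times\iota$ induce an action of $\D_m$ on $M'$. Invariant tensors on $M'$ are the same as invariant tensors on $N\times F$, and we identify them.

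Let $M=M_L$ be obtained from $M'$ by surgery on the four circles
$$\{p_1\}\times\alpha_1,\quad\{p_1\}\times\alpha_2,\quad\{p_2\}\times\beta_1,\quad\{p_2\}\times\beta_2 .$$

\begin{theorem}\label{diffeo}
For any choice of framings, $M$ is diffeomorphic to $\Sigma_q\times S^3$.
\end{theorem}

\begin{proof}
$M'$ bounds the flat $W$-bundle over $F$. Attaching four 2-handles to this bundle gives an oriented 6-manifold $\mathcal X$ with $\partial\mathcal X=M$ and $\mathcal X\simeq K\simeq\Sigma_q$.

We have $\pi_1(M')=\pi_1(N)\rtimes\pi_1(F)$, and $\alpha_1$ acts on $\pi_1(N)$ by $\varrho^{\pm1}$. By Lemma \ref{Ntop}, killing $\alpha_1$ kills $\pi_1(N)$. So $\pi_1(M)\to\pi_1(\mathcal X)$ is an isomorphism.

Embed $\Sigma_q$ in the interior of $\mathcal X$ as a homotopy equivalence. By general position, excision and duality, the complement of a tubular neighbourhood is a 6-dimensional h-cobordism. It is a product, because the Whitehead group of $\pi_1(\Sigma_q)$ vanishes \cite{Wal78}. Hence $M$ is the sphere bundle of an oriented rank four bundle over $\Sigma_q$, and this bundle is trivial if $w_2(\mathcal X)=0$.

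Finally, $H_2(\mathcal X;\Z)$ is generated by the section $\{p_1\}\times F$. Along it $T\mathcal X$ is the sum of $TF$, a trivial bundle and a flat $SO(2)$-bundle. The last of these has torsion Euler class and so is trivial. Thus $w_2(\mathcal X)=0$.
\end{proof}

\section{The Geometry of the 3-Manifolds}

In what follows, $C$ denotes a constant independent of $L$.

\begin{lemma}\label{Ngeom}
The injectivity radius of $N_L$ is bounded below, and $d(p_1,p_2)\to\infty$ as $L\to\infty$. The function $f=d(p_1,\cdot)$ satisfies
$$d(x,x')\leq|f(x)-f(x')|+C,\qquad f\leq f(p_2)+C .$$
\end{lemma}

\begin{proof}
The blocks are acylindrical, incompressible, and of finitely many types. By Thurston's compactness theorem \cite{Thu86}, the holonomy representations of the $\pi_1(X_i)$ lie, up to conjugacy, in a compact set of discrete faithful representations. So there are points $\tilde o_i\in\mathbb H^3$ moved at most $C$ by fixed generators of $\pi_1(X_i)$. Compactness also gives:

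$(*)$ a point moved a bounded distance by a fixed generating set of $\pi_1(X_i)$, or of a boundary subgroup, lies a bounded distance from $\tilde o_i$.

By $(*)$, the points belonging to adjacent lifts of blocks are a bounded distance apart. Straighten fixed triangulations of the blocks, sending the vertices to these points. We get a map $N\to N$, homotopic to the identity, that carries $X_i$ into the ball of radius $C$ about the image $o_i$ of $\tilde o_i$. This map is onto, so the $o_i$ are $C$-dense. Every point thus lies on two non-commuting loops of bounded length, and the Margulis lemma bounds the injectivity radius below.

The stabilizer $\D_m$ of a lift of $p_1$ acts on $\pi_1(X_0)$ by fixed automorphisms. By $(*)$, the orbit of $\tilde o_0$ under it has bounded diameter. The circumcentre of that orbit is the unique fixed point, so $d(p_1,o_0)\leq C$. Likewise $d(p_2,o_L)\leq C$.

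By \cite{FHS83}, the surface $X_{k-1}\cap X_k$ is isotopic to an embedded surface in any neighbourhood of its straightened image, hence within a bounded distance of $o_k$. Through each $o_i$ runs a loop of bounded length representing a non-peripheral element of $\pi_1(X_i)$. This loop can be homotoped to only one side of the surface. So for $k\leq j$, every path from $o_0$ to $o_j$ comes within a bounded distance of $o_k$. Therefore $f(o_j)\geq f(o_k)+d(o_k,o_j)-C$, which gives both inequalities.

The $L+1$ loops are pairwise non-conjugate. Given the injectivity radius bound, this forces the diameter, and hence $d(p_1,p_2)$, to tend to infinity.
\end{proof}

Let $U_1,U_2$ be the balls of a small fixed radius about $p_1,p_2$. Let $u$ be the continuous function that equals $0$ on $U_1$, equals a constant $R>0$ on $U_2$, and is harmonic with unit flux in between. It is $\D_m$-invariant. By the coarea formula,
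\begin{equation}\label{coarea}
\int_N\phi(u)|\nabla u|^2=\int_0^R\phi(t)\,dt\qquad\text{for every function }\phi .
\end{equation}

\begin{lemma}\label{ulem}
Outside $U_1\cup U_2$ we have $|\nabla^ku|\leq C_k$ for $k\geq1$. Moreover $d(x,x')\leq C|u(x)-u(x')|+C$. In particular $R\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{coarea}, the energy of $u$ on any set is at most its oscillation there. Interior and boundary elliptic estimates then give $\sup|\nabla u|^2\leq C\sup|\nabla u|$. This proves the first claim.

Consider a region $\{s\leq f\leq t\}$ between the two balls, with $t-s\geq1$. Its volume is at most $C(t-s)$. Pairing $du$ with $df/(t-s)$ over it gives the flux, which is $1$. So its energy is at least $(t-s)/C$. On the other hand, the level sets of $f$ have bounded diameter. By the maximum principle the energy is thus at most $|u(x)-u(x')|+C$, for any $x,x'$ with $f(x)=s$ and $f(x')=t$. Now apply Lemma \ref{Ngeom}.
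\end{proof}

Our small parameter $\e$ is defined by
$$R=\e^{-5/2}.$$

\section{Ricci Flat Metrics on $\R^2\times S^3$}\label{model}

The Riemannian Myers--Perry metric with one rotation parameter \cite{MP86} is
\begin{multline*}
g_\nu=d\tau^2-\Xi^{-1}(d\tau-\nu\sin^2\theta\,d\varphi)^2+\Xi\,(r^{-2}d\rho^2+d\theta^2)\\
+(r^2-\nu^2)\sin^2\theta\,d\varphi^2+r^2\cos^2\theta\,d\psi^2,
\end{multline*}
where $r^2=\rho^2+1+\nu^2$ and $\Xi=r^2-\nu^2\cos^2\theta$. It is Ricci flat. Put $\kappa=\sqrt{1+\nu^2}$. The Killing field $\partial_\tau-\nu\partial_\varphi$ vanishes at $\rho=0$, and its length grows there at rate $\kappa$. So for small $\nu$ the metric is smooth and complete on $\R^2\times S^3$. Here $(\rho,\kappa\tau)$ are polar coordinates on $\R^2$, and $(\theta,\varphi+\nu\tau,\psi)$ are Hopf coordinates on $S^3$. We choose $\nu$ so that $\nu/\kappa=1/m$.

At infinity use the coordinates
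$$z_1+iz_2=\sqrt{r^2-\nu^2}\,\sin\theta\,e^{i\varphi},\qquad z_3+iz_4=r\cos\theta\,e^{i\psi}.$$
Scale the metric by a factor $\mu>0$, and the coordinates $(z,\tau)$ by $\sqrt\mu$. The end is then the quotient of an exterior region of $\R^4\times\R$ by a screw motion. This motion rotates the $(z_1,z_2)$-plane through $2\pi/m$ and translates $\tau$ by
\begin{equation}\label{period}
\ell=2\pi\sqrt\mu/\kappa .
\end{equation}
On the end, with corresponding bounds on derivatives,
\begin{equation}\label{asym}
\mu g_\nu=g_{\rm flat}+k_\mu+O(\mu^{3/2}|z|^{-3}),\qquad k_\mu=\mu|z|^{-2}\bigl(d|z|^2-d\tau^2\bigr).
\end{equation}
The group $\D_m$ acts by isometries. The element $\varrho$ rotates the $(z_1,z_2)$-plane, and $\varsigma$ changes the signs of $z_2,z_3,z_4,\tau$.

The next lemma is related to the mode stability of higher dimensional black holes \cite{IK03}. We give a direct proof.

\begin{lemma}\label{nondeg}
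Let $m$ be large. If $k$ is a $\D_m$-invariant symmetric 2-tensor with $\Delta_{\rm Lic}k=0$ for $g_\nu$ and $\int(|\nabla k|^2+r^{-2}|k|^2)<\infty$, then $k=0$.
\end{lemma}

\begin{proof}
The Hardy inequality $\int r^{-2}|k|^2\leq C\int|\nabla k|^2$ and the bound $|{\rm Rm}|\leq Cr^{-4}$ hold uniformly in $m$. Solutions satisfy $\int|\nabla k|^2\leq C\int r^{-4}|k|^2$. So if the lemma fails as $m\to\infty$, normalized solutions converge to a non-zero solution $k$ of finite norm for the Schwarzschild metric
$$g=d\rho^2+s^2d\tau^2+r^2g_{S^3},\qquad r^2=1+\rho^2,\quad s=\rho/r .$$
This limit is invariant under $\varsigma$ and all rotations of the $(z_1,z_2)$-plane. Both $\tr k$ and $\mathcal Bk$ are annihilated by $\nabla^*\nabla$, so they vanish. Thus $k$ is trace-free and solves the linearized Ricci flat equation. We may assume that $k$ lies in one isotypic component of the isometry group $O(2)\times O(4)$.

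The sectional curvature is $3r^{-4}$ on $\R^2$, it is $r^{-4}$ on planes tangent to $S^3$, and it is $-r^{-4}$ on mixed planes. Write $k=fe+k_1+k_2$. Here $e=\operatorname{diag}(3,3,-2,-2,-2)/\sqrt{30}$, $k_1$ is the mixed part, and $k_2$ consists of the trace-free parts of the two diagonal blocks. Then
$$-2\<\mathring Rk,k\>\geq r^{-4}\bigl(-10f^2-2|k_1|^2+2|k_2|^2\bigr).$$
The positive radial function $r^{-2}$ satisfies $\nabla^*\nabla r^{-2}=4r^{-6}$. Hence $\int|\nabla_{\partial_\rho}k|^2\geq4\int r^{-4}|k|^2$. Let $r^{-1}\nabla^S$ be the covariant derivative of $g$ along the spheres. Since $e$ is parallel along $\R^2$, we obtain
\begin{equation}\label{schw}
0\geq\int s^{-2}(\partial_\tau f)^2+r^{-2}|\nabla^Sk|^2+r^{-4}\bigl(-6f^2+2|k_1|^2+6|k_2|^2\bigr).
\end{equation}
In particular $f\neq0$. Since $s^{-2}\geq\frac{27}4r^{-4}$, the function $f$ is independent of $\tau$.

The derivatives $\nabla^S_ie$, taken in an orthonormal frame of the unit sphere, are orthogonal mixed tensors of squared norm $5s^2/3$. So $|d_{S^3}f|\leq|\nabla^Sk|+\sqrt{5/3}\,s|k_1|$. As $r^{-2}+\frac56s^2\leq1$, Cauchy--Schwarz gives
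$$|d_{S^3}f|^2\leq r^2|\nabla^Sk|^2+2|k_1|^2 .$$
Spherical harmonics of degree at least two have eigenvalue at least $8>6$, so \eqref{schw} excludes them. Degree one is excluded because our symmetries fix no non-zero vector of $\R^4$. Hence $k$ is invariant under $O(2)\times O(4)$.

It remains to linearize Birkhoff's theorem. After subtracting the Lie derivative of $g$ along a smooth radial field, $k$ is a variation of the functions $s$ and $r$ that fixes $s(0)=0$ and $s'(0)=1$. The Ricci flat equations have the first integrals
$$s'r^3=C_1,\qquad r'=C_2s,\qquad r^2(1-r'^2)=C_1C_2,$$
which persist on linearizing. At $\rho=0$ they give $C_1=r(0)^3$ and $C_2=1/r(0)$. So the variation is determined by that of $r(0)$, and it comes from scaling. Thus $k=cg+\mathcal L_Xg$ with $X=\xi(\rho)\partial_\rho$ smooth.

The equation $\tr k=0$ reads $2(\rho r^2\xi)'=-5c\rho r^2$. Hence $\xi=O(\rho)$, and $s^{-2}k_{\tau\tau}\to c$ at infinity. Finiteness of the norm forces $c=0$, and then $\xi=0$. So $k=0$, a contradiction.
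\end{proof}

We now fix $m$ so that Lemma \ref{nondeg} holds.

\section{Geodesics between Two Strata}

Put $D=d(\SS_A,\SS_B)$. All curves in this section are parametrized by $[0,1]$.

\begin{lemma}\label{gamma}
There is a unique geodesic $\gamma$ of length $D>0$ from $\SS_A$ to $\SS_B$, and it has the following properties.
\begin{enumerate}
\item Paths of speed at most $D+o(1)$, whose endpoints approach $\SS_A$ and $\SS_B$ respectively, converge uniformly to $\gamma$.
\item The interior of $\gamma$ lies in $\T$. The curves pinched at $\gamma(0)$ are exactly those of $A$, and those pinched at $\gamma(1)$ are exactly those of $B$.
\item For $\alpha\in A\cup B$, the function $n_\alpha$ has a limit $v_\alpha>0$ at the corresponding end of $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take points of $\SS_A$ and $\SS_B$ a bounded distance apart. Under Brock's quasi-isometry \cite{Bro03} they correspond to pants decompositions containing $A$ and $B$, a bounded distance apart in the pants graph. Every non-annular subsurface is cut by a curve of $A\cup B$. So all their subsurface projections are uniformly close to those of one fixed pants decomposition. By the distance formula \cite{MM00}, the points lie in a bounded set. A convex lower semicontinuous function on a complete CAT(0) space attains its minimum if it has a non-empty bounded sublevel set. Hence a shortest geodesic $\gamma$ exists. By Lemma \ref{curves}(1) no curve is pinched at both ends, so $D>0$ and the interior of $\gamma$ lies in $\T$.

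The nearest point projection onto $\gamma$ is 1-Lipschitz. It sends $\SS_A$ to $\gamma(0)$ and $\SS_B$ to $\gamma(1)$, since the angles there are at least $\pi/2$. Let $I$ be a compact interior subarc of $\gamma$ and let $d_1>0$. The curvature is strictly negative near $I$. So over $I$, and outside the $d_1$-neighbourhood of $\gamma$, the projection contracts lengths by a fixed factor less than $1$. A path as in (1) must therefore eventually come within $d_1$ of $I$. This proves (1) and the uniqueness of $\gamma$.

Let $A'\supset A$ be the set of curves pinched at $\gamma(0)$. By \eqref{nder}, $n_\alpha$ has a limit $v_\alpha$ at $t=0$ for each $\alpha\in A'$. If $v_\alpha=0$, then \eqref{nder} and Gronwall's inequality give $x_\alpha\equiv0$ near $t=0$, which is false. So $v_\alpha>0$. By (W3), $\sum_{A'}v_\alpha^2\leq D^2$. By minimality and (W2),
$$D^2t^2=d(\gamma(t),\SS_A)^2\leq\sum_Ax_\alpha(\gamma(t))^2\leq t^2\sum_Av_\alpha^2+o(t^2).$$
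Hence $A'=A$. The other end is treated in the same way.
\end{proof}

By uniqueness, $\gamma$ is fixed by $\iota$.

\begin{proposition}\label{apriori}
Let $c_k$ be curves of bounded speed in a bounded subset of $\T$, with $\int|\nabla_t\dot c_k|\to0$. Suppose that $\ell_\alpha(c_k(0))\to0$ for $\alpha\in A$, that $\ell_\beta(c_k(1))\to0$ for $\beta\in B$, and that
$$\dot c_k(0)=\sum_Av_{\alpha,k}\lambda_\alpha+o(1),\qquad-\dot c_k(1)=\sum_Bv_{\beta,k}\lambda_\beta+o(1),$$
with non-negative coefficients. Then $c_k\to\gamma$ uniformly, the speed tends to $D$, and $v_{\alpha,k}\to v_\alpha$ for all $\alpha\in A\cup B$. For large $k$, the systole along $c_k$ is at least the minimum of the four end lengths above.
\end{proposition}

\begin{proof}
Write $c=c_k$. Its speed is $l+o(1)$, where $l=|\dot c(0)|$. For a point $o\in\T$ near $\gamma(0)$, the function $f(t)=\frac12d(c(t),o)^2$ satisfies $f''\geq|\dot c|^2-C|\nabla_t\dot c|$. Convexity of the $x_\alpha$ gives
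$$f'(0)\geq\sum_Av_{\alpha,k}\bigl(x_\alpha(c(0))-x_\alpha(o)\bigr)-o(1).$$
Letting $o\to\gamma(0)$ we find
$$d(c(1),\gamma(0))^2\geq d(c(0),\gamma(0))^2+l^2-o(1).$$
The same holds with the ends exchanged. Add the two inequalities. In a CAT(0) quadrilateral, the sum of the squared diagonals is at most the sum of the squared sides. Hence $2l^2\leq l^2+D^2+o(1)$. By Lemma \ref{gamma}(1), $c_k\to\gamma$. As the total acceleration tends to zero, the convergence is $C^1$ on compact subsets of $(0,1)$.

Fix a small $t_0>0$ and $\alpha\in A$. By \eqref{nder}, along $c_k$ we have $n_\alpha(0)=n_\alpha(t_0)+O(t_0^4)+o(1)$. The same holds along $\gamma$. Also $n_\alpha(0)=v_{\alpha,k}+o(1)$ by (W3). Letting $t_0\to0$ gives $v_{\alpha,k}\to v_\alpha$.

Along $c_k$, the derivative $\dot x_\alpha$ starts near $v_\alpha>0$, and $\ddot x_\alpha\geq-C|\nabla_t\dot c_k|$ by convexity. So $\ell_\alpha$ increases on $[0,t_0]$. The same argument applies to $B$ on $[1-t_0,1]$. All remaining lengths are bounded below, by Lemma \ref{gamma}(2) and the convergence to $\gamma$.
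\end{proof}

The forces exerted by the surgeries will be the gradients of
$$V_A=\kappa^2\sum_{\alpha\in A}\ell_\alpha^3,\qquad V_B=\kappa^2\sum_{\beta\in B}\ell_\beta^3 .$$

\begin{lemma}\label{minim}
For large $R'$, the function
$$\mathcal E(y_1,y_2)=\frac{d(y_1,y_2)^2}{2R'}+V_A(y_1)+V_B(y_2)$$
has exactly one critical point in $\T\times\T$. It is non-degenerate and fixed by $\iota$. As $R'\to\infty$, the geodesics from $y_1$ to $y_2$ satisfy the hypotheses of Proposition \ref{apriori}.
\end{lemma}

\begin{proof}
The Hessian is positive definite, so there is at most one critical point, and it is non-degenerate and $\iota$-invariant. Extend $\mathcal E$ to $\overline\T\times\overline\T$. By Lemma \ref{gamma}(1), the sublevel set $\{\mathcal E\leq D^2/2R'\}$ shrinks to $(\gamma(0),\gamma(1))$ as $R'\to\infty$. So there is a minimizer $(y_1,y_2)$, and the geodesic $\sigma$ from $y_1$ to $y_2$ is close to $\gamma$. Only curves of $A$ can be pinched at $y_1$.

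Suppose that $\alpha_1$ is pinched at $y_1$. By \eqref{nder}, $n_{\alpha_1}\geq v_{\alpha_1}/2$ along $\sigma$ near $t=0$. By (W3) there is then a fixed $c_0>0$ such that, for small $t$,
$$x_{\alpha_2}(\sigma(t))\leq x_{\alpha_2}(y_1)+(1-c_0)|\dot\sigma|t .$$
By (W2), we can lower $x_{\alpha_2}$ by a given amount by moving at most that distance towards $\SS_{\{\alpha_2\}}$. So there is a point $y_1'$ within $(1-c_0)|\dot\sigma|t$ of $\sigma(t)$ with $x_{\alpha_2}(y_1')\leq x_{\alpha_2}(y_1)$. It satisfies $x_{\alpha_1}(y_1')=O(t)$. Therefore
$$d(y_1',y_2)\leq d(y_1,y_2)-c_0|\dot\sigma|t,\qquad V_A(y_1')\leq V_A(y_1)+O(t^6).$$
This contradicts minimality. The other three curves are excluded in the same way.

Thus the minimizer is an interior critical point. There $\dot\sigma(0)=R'\grad V_A$ and $-\dot\sigma(1)=R'\grad V_B$, which gives the last claim.
\end{proof}

\section{The Approximate Metrics}

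\subsection{The Parameters}
Let $\T^\iota\subset\T$ be the fixed set of $\iota$. It is totally geodesic and contractible. Put $n=\lfloor R\rfloor-1$. Fix an even bump function $\phi\geq0$ with integral $1$, supported in $[-\frac1{10},\frac1{10}]$, and put $\phi_j(t)=\phi(t-j)$ for $1\leq j\leq n$.

A {\it parameter} consists of a point $y\in\T^\iota$ and vectors $a_1,\dots,a_n\in T_y\T^\iota$ with $\sum a_j=0$. It determines a curve $c:[0,R]\to\T^\iota$ by
$$c(R/2)=y,\qquad\dot c(0)=0,\qquad\nabla_t\dot c=\sum_j\phi_j(t)a_j .$$
Here and below, tangent spaces along $c$ are identified by parallel transport. The curve is constant near both ends.

There is a constant $c_1>0$ such that
\begin{equation}\label{force}
R\grad V_A=\sum_Ac_1(\ell_\alpha/\e)^{5/2}\lambda_\alpha,
\end{equation}
and similarly for $B$. Fix $\Lambda$ so that the four numbers $(v_\alpha/c_1)^{2/5}$ lie in $(\Lambda^{-1},\Lambda)$. Fix $d_0>0$ so that the closed $d_0$-ball about $\gamma(\frac12)$ is compact in $\T$. Let $\OO$ be the open set of parameters for which $c$ exists on $[0,R]$ and
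\begin{equation}\label{O}
\begin{gathered}
d(y,\gamma(\tfrac12))<d_0,\qquad\sum|a_j|<4D\e^{5/2},\qquad\operatorname{sys}c(t)>\frac{\e}{2\Lambda}\ \text{ for all }t,\\
\Lambda^{-1}\e<\ell_\alpha(c(0)),\,\ell_\beta(c(R))<\Lambda\e\qquad(\alpha\in A,\ \beta\in B).
\end{gathered}
\end{equation}
For fixed $L$, these curves have bounded length and stay in a thick part of $\T$. So they stay in a compact set, and $\overline\OO$ is compact. All estimates below are for large $L$ and are uniform on $\overline\OO$.

\subsection{The Metric on $M'$}
Let $h(t)$ be an $\iota$-invariant horizontal lift of $c$. Let $Z_i(t)$ be a parallel orthonormal frame of the $\iota$-invariant part of $\Q(h(t))$. The next lemma holds for every parallel unit field in $\Q(h(t))$.

\begin{lemma}\label{fibre}
For $j\geq1$ and $k\geq0$, in the Sobolev and $C^k$ norms of $(F,h(t))$,
\begin{gather*}
\|Z_i\|_{H^k}\leq C,\qquad|Z_i|_{C^k}\leq C\e^{-1/2},\qquad\|\partial_t^jZ_i\|_{H^k}\leq C\e^2,\\
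\|\partial_t^jh\|_{H^k}\leq C\e^{5/2},\qquad|\partial_t^jh|_{C^k}\leq C\e^2 .
\end{gather*}
\end{lemma}

\begin{proof}
Elliptic estimates in $H^k$ follow by integration by parts and depend only on curvature, so they are uniform. A unit disc of $\mathbb H^2$ maps to $F$ with multiplicity at most $C/\e$. Hence $|\cdot|_{C^k}\leq C\e^{-1/2}\|\cdot\|_{H^{k+2}}$. This gives the first two bounds.

We have $\dot h=\sum v^i(t)Z_i$, where the $v^i$ and all their derivatives are $O(\e^{5/2})$. Differentiate $\tr Z_i=0$ and $\delta Z_i=0$, and use $\dot Z_i\perp\Q(h)$. This gives
$$\dot Z_i=\tfrac12\<\dot h,Z_i\>h+\delta_0^*(\delta\delta_0^*)^{-1}\bigl(\nabla\dot h*Z_i+\dot h*\nabla Z_i\bigr),$$
where $*$ denotes contractions. By Lemma \ref{koiso}, $\|\dot Z_i\|_{H^k}\leq C|\dot h|_{C^{k+1}}\leq C\e^2$. The remaining bounds follow by induction on $j$, on differentiating the formulas for $\dot h$ and $\dot Z_i$.
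\end{proof}

Define a smooth invariant metric on $M'$ by
$$G=g_N+h(u).$$
Over $U_1$ and $U_2$ it is locally a product, and Einstein. Since $\dot h\in\Q(h)$, and $u$ is harmonic wherever $h(u)$ varies, the curvature formulas for a fibration give
$$\Ric(G)+G=-\tfrac14|\dot h|^2du^2+|\nabla u|^2\bigl(-\tfrac12\ddot h+\tfrac14|\dot h|^2h\bigr).$$
Put $\Theta_{ji}=\phi_j(u)|\nabla u|^2Z_i(u)$. With $a_j=\sum_ia_j^iZ_i$ this becomes
\begin{equation}\label{RicG}
\Ric(G)+G=-\tfrac12\sum a_j^i\Theta_{ji}+E_1 .
\end{equation}
The remainder $E_1$ is orthogonal to $\Q(h)$ on every fibre.

Consider the slabs $N_j=\{|u-j|\leq2\}$ for $1\leq j\leq n$. They cover $N$ with bounded overlap, and they have bounded diameter by Lemma \ref{ulem}. By Lemma \ref{fibre}, $E_1$ has $H^k$ norm $O(\e^{9/2})$ over each slab. Hence
\begin{equation}\label{E1}
\|E_1\|_{H^k(M')}\leq C\e^{9/2}R^{1/2}=C\e^{13/4},\qquad|\Ric(G)+G|\leq C\e^2 .
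\end{equation}

\subsection{The Surgeries}
Represent the four curves by geodesics. Consider one of the four surgery circles, of length $\ell\asymp\e$. Near it use normal coordinates $(z_1,z_2,z_3)$ on $N$ and Fermi coordinates $(z_4,\tau)$ on the collar in $F$. By the collar lemma these are valid on a tube of fixed radius, and there
$$G=g_N+dz_4^2+\cosh^2\!z_4\,d\tau^2=g_{\rm flat}+O(|z|^2).$$
The involution $\iota$ acts on the collar by $(z_4,\tau)\mapsto(-z_4,-\tau)$. So the identification of coordinates and the action of $\D_m$ are those of Section \ref{model}, up to a reflection of $\varphi$.

Define $\mu$ by \eqref{period}, and put
$$r_0=\e^{5/8}.$$
Let $\chi$ be a cutoff function equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Replace the tube $\{|z|\leq r_0\}$ by the corresponding compact region of $(\R^2\times S^3,\mu g_\nu)$. On the annulus $r_0\leq|z|\leq2r_0$ use the metric $G+\chi(|z|/r_0)(\mu g_\nu-G)$. Doing this at all four circles gives an invariant metric $g_0$ on $M$. Write
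$$\Ric(g_0)+g_0=-\tfrac12\sum a_j^i\Theta_{ji}+E .$$
Then $E=E_1$ outside the tubes and $E=g_0$ inside radius $r_0$. On the annuli, \eqref{asym} gives
\begin{equation}\label{annulus}
E=\Ric'_{\rm flat}(\chi k_\mu)+O(1+\e^3r_0^{-5})=O(\e^2r_0^{-4}),
\end{equation}
where $\Ric'_{\rm flat}$ is the linearized Ricci curvature.

Let $r$ be a smooth invariant weight on $M$. It is comparable to $\e$ in the four cores, to $|z|$ in the necks, and to $1$ elsewhere, and $|\nabla^jr|\leq Cr^{1-j}$. Then $|\nabla^j{\rm Rm}|\leq Cr^{-2-j}$. Define
$$\|w\|_k^2=\sum_{j=0}^k\int_Mr^{2j-2}|\nabla^jw|^2 .$$
The part of a tube with $r\leq2r_0$ has volume $O(\e r_0^4)$. So \eqref{E1} and \eqref{annulus} give
\begin{equation}\label{Eest}
\|r^2E\|_4\leq C\bigl(\e^{5/2}r_0^{-1}+\e^{1/2}r_0^3+\e^{13/4}\bigr)\leq C\e^{15/8}.
\end{equation}

The only collapse is along circles of length at least $\e/C$. Thus a ball of radius $r/C$ is covered, with multiplicity at most $Cr/\e$, by a ball with bounded geometry at scale $r$. The Sobolev inequality on the latter gives
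\begin{equation}\label{sob}
r^j|\nabla^jw|\leq C\e^{-1/2}r^{-1}\|w\|_{j+3}\leq C\e^{-3/2}\|w\|_{j+3}.
\end{equation}
Finally, the Hardy inequality in the four $z$-variables gives, on both $M$ and $M'$,
\begin{equation}\label{hardy}
\int r^{-2}|w|^2\leq C\int\bigl(|\nabla w|^2+|w|^2\bigr).
\end{equation}

\section{Einstein Metrics}

Call a symmetric 2-tensor {\it admissible} if it is $\D_m$-invariant and $L^2$-orthogonal to all the $\Theta_{ji}$.

\subsection{Solving Modulo the $\Theta_{ji}$}

\begin{lemma}\label{outer}
On $(M',G)$, admissible tensors satisfy $\|w\|_{H^1}^2\leq C\<Pw,w\>$.
\end{lemma}

\begin{proof}
By Lemma \ref{fibre}, the connection and curvature of $G$ differ by $O(\e^2)$ from those of the product with $h$ frozen. Let $\partial_N$ be the derivative along $N$ in the product splitting. Up to an error $O(\e^2)\|w\|_{H^1}^2$, the form $\<2Pw,w\>$ equals
$$I(w)=\int|\partial_Nw|^2+|\nabla^Fw|^2-2\<\mathring R^Nw_{NN},w_{NN}\>-2\<\mathring R^Fw_{FF},w_{FF}\> .$$
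Let $\Pi w$ be the fibrewise projection of $w_{FF}$ to $\Q(h)$. Apply Lemma \ref{koiso} along $N$ to $w_{NN}$, and along $F$ to $w_{FF}$ and to the mixed part. Recall that the area form of $h(t)$ is constant. We get
$$I(w)\geq\tfrac12\|w-\Pi w\|^2+\|\partial_Nw_{FF}\|^2 .$$

Let $w^i:N\to\R$ be the components of $\Pi w$ in a parallel orthonormal frame of $\Q(h(u))$ consisting of $\iota$-eigenvectors. By Lemma \ref{fibre},
$$\|dw^i\|\leq\|\partial_Nw_{FF}\|+C\e^2\|w\| .$$
Each $w^i$ has mean zero for each probability measure $\phi_j(u)|\nabla u|^2d{\rm vol}_N$. For the invariant directions this is admissibility. For the others it holds because $w^i$ is odd under $\varsigma$. These measures have bounded density and are supported in the slabs $N_j$. Applying the Poincar\'e inequality on bounded neighbourhoods of the slabs and summing gives $\|w^i\|\leq C\|dw^i\|$.

Thus $\|w\|^2\leq CI(w)$. Since also $\|\nabla w\|^2\leq C(I(w)+\|w\|^2)$, the lemma follows.
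\end{proof}

\begin{proposition}\label{linear}
For every invariant $f$ on $(M,g_0)$ there are a unique admissible $w$ and unique numbers $b_j^i$ with $Pw=f+\frac12\sum b_j^i\Theta_{ji}$. They satisfy $\|w\|_6\leq C\|r^2f\|_4$.
\end{proposition}

\begin{proof}
Choose a large constant $\Omega$ and invariant cutoffs with $\zeta^2+\zeta'^2=1$. Here $\zeta=0$ for $r\leq\Omega\e$ and $\zeta=1$ for $r\geq2\Omega\e$. On the support of $\zeta$, the metrics $g_0$ and $G$ differ by $O(\Omega^{-2})+o(1)$ in the $C^2$ norm at scale $r$. If $w$ is admissible, so is $\zeta w$. Lemma \ref{outer} and \eqref{hardy} then give $\|\zeta w\|_1^2\leq C\<P\zeta w,\zeta w\>$, once $\Omega$ is fixed large. Adding the contribution of $\zeta'w$ and the cutoff terms, we obtain
\begin{equation}\label{garding}
\|w\|_1^2\leq C\<Pw,w\>+C\e^{-2}\int_{r\leq2\Omega\e}|w|^2 .
\end{equation}

We claim that $\|w\|_1\leq C\sup|\<Pw,w'\>|$, the supremum being over admissible $w'$ with $\|w'\|_1\leq1$. If not, take counterexamples with $L\to\infty$ and $\|w\|_1=\e^{3/2}$. Rescale each core to $(\R^2\times S^3,g_\nu)$. By \eqref{garding} and Rellich's theorem, on one core a subsequence converges weakly to a non-zero invariant tensor of finite norm. Invariant test tensors supported in the tubes are admissible, so the limit solves $\Delta_{\rm Lic}k=0$. This contradicts Lemma \ref{nondeg} and proves the claim.

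The claim gives $\|w\|_1\leq C\|r^2f\|_0$. Since $P$ is self-adjoint and elliptic, it also gives existence and uniqueness.

The $\Theta_{ji}$ are mutually orthogonal and bounded in $H^4$. Their $L^2$ norms are bounded below, by \eqref{coarea} and the volume bound on slabs. Pairing the equation with them gives $(\sum|b_j^i|^2)^{1/2}\leq C(\|w\|_1+\|r^2f\|_0)$. Finally, integration by parts and the curvature bounds give $\|w\|_6\leq C(\|r^2Pw\|_4+\|w\|_1)$.
\end{proof}

Write $\Phi(w)=\Phi(0)+Pw+\mathcal N(w)$, with $\Phi$ as in \eqref{Phi}. The remainder $\mathcal N(w)$ is a sum of terms $w*\nabla^2w$, $\nabla w*\nabla w$ and ${\rm Rm}*w*w$, with coefficients depending smoothly on $w$. After at most four differentiations, all factors but one in each term carry at most three derivatives. So by \eqref{sob}, for $\|w\|_6,\|w'\|_6\ll\e^{3/2}$,
$$\|r^2(\mathcal N(w)-\mathcal N(w'))\|_4\leq C\e^{-3/2}(\|w\|_6+\|w'\|_6)\|w-w'\|_6 .$$
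Since $\frac{15}8>\frac32$, the estimate \eqref{Eest} and the contraction principle give a locally unique admissible solution of
\begin{equation}\label{sol}
Pw+E+\mathcal N(w)=\tfrac12\sum b_j^i\Theta_{ji},\qquad\|w\|_6\leq C\e^{15/8}.
\end{equation}
The vectors $b_j=\sum_ib_j^iZ_i\in T_y\T^\iota$ depend continuously on the parameter in $\overline\OO$, because all the data do. By construction, $\Phi(w)=\frac12\sum(b_j^i-a_j^i)\Theta_{ji}$.

\begin{lemma}\label{gauge}
If $a_j=b_j$ for all $j$, then $g=g_0+w$ is smooth and $\Ric(g)=-g$.
\end{lemma}

\begin{proof}
We have $\Phi(w)=0$, so $w$ is smooth by elliptic regularity. Put $\xi=\mathcal B_{g_0}w$. The Bianchi identity gives $\nabla^*\nabla\xi=\Ric(g)\xi$. By \eqref{E1}, \eqref{annulus}, \eqref{sob} and \eqref{sol}, we have $|\Ric(g)+g|=o(1)\,r^{-2}$. Therefore
$$\int\bigl(|\nabla\xi|^2+|\xi|^2\bigr)\leq o(1)\int r^{-2}|\xi|^2 ,$$
and \eqref{hardy} forces $\xi=0$.
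\end{proof}

\subsection{The Obstruction}
Take the piecewise linear partition of unity on $\R$ with nodes $1,\dots,n$, whose members are constant outside $[1,n]$. Convolve it with $\phi$ to get functions $\eta_1,\dots,\eta_n$. Each $\eta_j''$ is a linear combination of the $\phi_k$. The matrix
$$\Gamma_{jk}=\int\eta_j\phi_k\,dt$$
is symmetric and tridiagonal. Its rows sum to $1$, and its off-diagonal entries lie in $[0,\frac1{10}]$. Define vectors $\mathsf f_j\in T_y\T^\iota$ by
$$\mathsf f_1=\grad V_A(c(0)),\qquad\mathsf f_n=\grad V_B(c(R)),\qquad\mathsf f_j=0\ \text{ otherwise}.$$

\begin{proposition}\label{obstruction}
We have $\Gamma b=\mathsf f+e$, where $\sum_j|e_j|\leq C\e^{21/8}$.
\end{proposition}

\begin{proof}
Pair \eqref{sol} with $T_{ji}=\zeta\,\eta_j(u)Z_i(u)$, where $\zeta$ is the cutoff used above. By \eqref{coarea},
$$\tfrac12(\Gamma b)_j^i=\<w,PT_{ji}\>+\<\mathcal N(w),T_{ji}\>+\<E,T_{ji}\> .$$
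We estimate the three terms, summed over $j$.

For the metric $G$, Lemma \ref{fibre} and the harmonicity of $u$ give
$$P_G(\eta_j(u)Z_i)=-\tfrac12\eta_j''(u)|\nabla u|^2Z_i+O_{L^2}(\e^2),$$
with support over $N_j$. The first term on the right is a combination of the $\Theta_{ki}$, so it is orthogonal to $w$. The error terms contribute at most $C\e^2n^{1/2}\|w\|_0\leq C\e^{21/8}$ in total. Passing to $g_0$ and inserting $\zeta$ changes $PT_{ji}$ only for $j=1,n$, and only where $r\leq Cr_0$. The change is $O(\e^{-1/2}(\e^2r^{-4}+1))$, and it contributes at most $C\e\|w\|_0\leq C\e^{23/8}$.

The $L^1$ norm of $\mathcal N(w)$ is at most $C\|w\|_2^2$, and $\sum_j|T_{ji}|\leq C\e^{-1/2}$. So the second term contributes $O(\e^{13/4})$.

Since $E_1$ is fibrewise orthogonal to $\Q(h)$, only the four tubes contribute to the third term. Fix one tube, with core geodesic $\alpha$ of length $\ell$, and write $Z=Z_i$. The region inside radius $r_0$ and the remainder in \eqref{annulus} contribute
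$$O\bigl(\e^{-1/2}\cdot\e r_0^4\cdot(1+\e^3r_0^{-5})\bigr)=O(\e^{23/8}).$$
In the remaining integral we may use the flat metric and replace $Z$ by its value at $z=0$, with error $O(\e^{5/2}r_0)$.

It remains to integrate $\Ric'=\Ric'_{\rm flat}(\chi k_\mu)$ over the annulus in $\R^4$. With $\Delta=\sum\partial_{z_a}^2$ we have
$$\Ric'_{\tau\tau}=\tfrac\mu2\Delta(\chi|z|^{-2}),\qquad\tr\Ric'=\sum_{a,b}\partial_a\partial_b\bigl(\mu\chi z_az_b|z|^{-4}\bigr).$$
By the divergence theorem, these have integrals $2\pi^2\mu$ and $-2\pi^2\mu$. By rotational symmetry, the integral of $\Ric'$ is therefore $\pi^2\mu\,(2d\tau^2-\sum dz_a^2)$. Now $Z$ is trace-free on $F$, and $d\ell_\alpha(Z)=\frac12\int_\alpha Z_{\tau\tau}\,d\tau$. Using \eqref{period}, the tube contributes
$$\pi^2\mu\int_\alpha(2Z_{\tau\tau}-Z_{44})\,d\tau=6\pi^2\mu\,d\ell_\alpha(Z)=\tfrac12\,d(\kappa^2\ell_\alpha^3)(Z).$$
Summing over the tubes gives $\frac12\mathsf f$.
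\end{proof}

\subsection{Balancing}

\begin{proof}[Proof of Theorem \ref{main}]
For $s\in[0,1]$ put $\Gamma_s=(1-s)I+s\Gamma$ and
$$\Psi_s(y,a)=a-\Gamma_s^{-1}(\mathsf f+se)\in(T_y\T^\iota)^n .$$
The matrix $I-\Gamma_s$ is tridiagonal, has zero column sums, and has $\ell^1$ norm at most $\frac25$. So $\Gamma_s^{-1}$ has $\ell^1$ norm at most $\frac53$. Its columns sum to $1$ and decay exponentially away from the diagonal. After trivializing $T\T^\iota$, each $\Psi_s$ is a continuous map from $\overline\OO$ to a vector space of the same dimension. Note that $\Psi_1=a-b$.

We first show that for large $L$ no $\Psi_s$ vanishes on $\partial\OO$. Consider zeros in $\overline\OO$ with $L\to\infty$. By Proposition \ref{obstruction}, the total acceleration of $c$ on $[\e^{-1},R-\e^{-1}]$ is $o(\e^{5/2})$. Moreover,
$$\dot c(\e^{-1})=\mathsf f_1+o(\e^{5/2}),\qquad\dot c(R-\e^{-1})=-\mathsf f_n+o(\e^{5/2}).$$
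On $[0,\e^{-1}]$ the curve moves a distance $O(\e^{3/2})$, while $x_\alpha\asymp\e^{1/2}$ for $\alpha\in A$. By (W3), on that interval $\ell_\alpha$ changes by a factor $1+o(1)$, and $\lambda_\alpha$ is parallel up to $o(1)$. The same holds at the other end.

Reparametrize the middle part of $c$ by $[0,1]$. By \eqref{force} it satisfies the hypotheses of Proposition \ref{apriori}, with $v_{\alpha,k}=c_1(\ell_\alpha/\e)^{5/2}$. The proposition gives the following.
\begin{itemize}
\item The point $y$ tends to $\gamma(\frac12)$.
\item The four ratios $\ell_\alpha/\e$ tend to $(v_\alpha/c_1)^{2/5}$.
\item The systole is at least $(1-o(1))\,\e/\Lambda$.
\item Both $R|\mathsf f_1|$ and $R|\mathsf f_n|$ tend to $D$, so $\sum|a_j|\leq(\frac{10}3D+o(1))\e^{5/2}$.
\end{itemize}
Hence all the inequalities \eqref{O} are strict, and the zeros lie in $\OO$.

It follows that $\Psi_1$ and $\Psi_0$ have the same degree on $\OO$. The equation $\Psi_0=0$ says that $a_j=0$ for $1<j<n$, and that
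$$a_1=\grad V_A(c(0)),\qquad-a_1=\grad V_B(c(R)).$$
When the intermediate $a_j$ vanish, $c$ is a reparametrized geodesic of length $(n-1)|a_1|$. The map $(y,a_1)\mapsto(c(0),c(R))$ is then injective and a local diffeomorphism. In these coordinates, the two remaining components of $\Psi_0$ are minus the gradient of the function $\mathcal E$ of Lemma \ref{minim}, with $R'=n-1$. By that lemma and Proposition \ref{apriori}, $\Psi_0$ has exactly one zero in $\OO$, and this zero is non-degenerate. The degree is therefore $\pm1$.

So for every large $L$ there is a parameter with $a=b$. By Lemma \ref{gauge}, the metric $g_L=g_0+w$ on $M_L$ satisfies $\Ric(g_L)=-g_L$. By Theorem \ref{diffeo}, $M_L$ is diffeomorphic to $\Sigma_q\times S^3$. By \eqref{sob} and \eqref{sol}, the volume of $g_L$ is $(1+o(1))\operatorname{Vol}(N_L)\operatorname{Area}(F)$, which tends to infinity by Lemma \ref{Ngeom}. Metrics with the same non-zero Einstein constant and different volumes are not homothetic. Finally, $S^2\times S^3$ also carries a product Einstein metric of positive scalar curvature.
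\end{proof}

\end{document}
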